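\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{fullpage,hyperref}
\usepackage{algorithm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\depth}{depth}

\begin{document}

\title{Efficient Round-Optimal Protocols for Statistical\\ Secret Sharing and Secure Computation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study verifiable secret sharing and secure multiparty computation with
statistical security, when $n$ parties have private channels and broadcast and
any minority of them may be malicious. Applebaum, Kachlon and Patra (STOC 2023)
gave protocols with the optimal number of rounds: three for sharing a secret and
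four for general computation. Their protocols take time exponential in $n$, as
does the earlier three-round sharing protocol of Kumaresan, Patra and Pandu
Rangan. They left open whether polynomial time is possible.

We show that it is. For every $t<n/2$ we give polynomial-time protocols for
verifiable secret sharing with three sharing rounds and one reconstruction
round, for every polynomial-size single-input functionality in three rounds, and
for every $\mathrm{NC}^1$ functionality in four rounds. All three guarantee
output delivery against a rushing adversary, and use neither setup nor
computational assumptions. The main tool is a polynomial-size
information-theoretic signature that can be opened in the third round, with all
honest parties agreeing on whether the opening is valid.
\begin{flushright}
\emph{``To err is human; to forgive, divine.''}\\ - Alexander Pope
\end{flushright}
\end{abstract}

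\section{Introduction}

Rabin and Ben-Or~\cite{RB89} proved that parties with private channels and
broadcast can compute any function with statistical security, as long as a
majority of them is honest. Their protocol rests on \emph{verifiable secret
sharing} (VSS)~\cite{CGMA85}, in which a dealer who may be cheating becomes
committed to a value that stays hidden until the parties reconstruct it. The
number of rounds needed in this model is now known. Sharing a secret takes three
rounds~\cite{PCRR09,KPR10}, and general multiparty computation (MPC) takes
four~\cite{AKP20b,AKP23}.

The protocols that attain these bounds, however, have cost exponential in the
number of parties. For VSS, the gap between three rounds at exponential cost and
four rounds at polynomial cost dates from 2010~\cite{KPR10}. Applebaum, Kachlon
and Patra~\cite{AKP23} left open the problem of making their round-optimal
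protocols for VSS, single-input functionalities and general MPC efficient.

In this paper we solve the problem for all three tasks. Our protocols have the
optimal number of rounds, the optimal resilience, and cost polynomial in the
number of parties.

\subsection{The Problem}

There are $n$ parties, who communicate in synchronous rounds. In each round a
party may send a private message to every other party, and may also broadcast.
There is no setup. Before the protocol starts, a computationally unbounded
adversary corrupts fewer than $n/2$ parties, who may then behave arbitrarily. The
adversary is \emph{rushing}: it chooses its messages for a round after seeing
that round's honest broadcasts and the messages addressed to corrupt parties. We
write $\kappa$ for the security parameter.

A VSS protocol has a sharing phase and a reconstruction phase. If the dealer is
honest, the adversary's view of the sharing phase must be independent of the
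secret. Moreover, except with probability $2^{-\kappa}$, the honest parties'
views of the sharing phase must determine a value that all of them output in the
reconstruction phase. This value must be the secret if the dealer is honest.

A protocol \emph{securely computes} a functionality $f$ if for every adversary
there is a simulator with the following property. The simulator submits the
corrupt inputs to a trusted party, which evaluates $f$ and delivers all outputs.
The simulated view of the adversary, together with the honest outputs, is within
statistical distance $2^{-\kappa}$ of its counterpart in the real protocol. The
simulator cannot abort, so this definition includes guaranteed output delivery.

A \emph{single-input functionality} is a deterministic function of one party's
input that gives each party its own output. An example is a zero-knowledge proof
for an NP statement with many verifiers, who must all reach the same verdict.

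\subsection{Related Work}

For perfect security the optimal resilience is $t<n/3$~\cite{BGW88}. Gennaro,
Ishai, Kushilevitz and Rabin~\cite{GIKR01} showed that perfect VSS then takes
exactly three sharing rounds. Their three-round protocol had exponential cost,
and Fitzi et al.~\cite{FGGRS06} gave an efficient one. Perfect MPC takes exactly
four rounds~\cite{AKP20a}.

For statistical security with $t<n/3$, two sharing rounds suffice for
VSS~\cite{PCRR09} and three rounds suffice for MPC~\cite{AKP20b}. The same papers
show that neither is possible when $t\ge n/3$. Hirt, Liu-Zhang and
Marsicano~\cite{HLM26} have recently studied when a VSS protocol can finish early
if few parties are actually corrupt.

Two papers on the case $t<n/2$ are closest to ours. Kumaresan, Patra and Pandu
Rangan~\cite{KPR10} gave VSS with three sharing rounds and exponential cost, and
VSS with four sharing rounds and polynomial cost. Applebaum, Kachlon and
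Patra~\cite{AKP23} gave round-optimal VSS, three-round protocols for single-input
functionalities with a matching lower bound, and four-round MPC. All of their
protocols are exponential in $n$. They identified the key primitive, a signature
that can be opened early with an agreed outcome. Our public signatures play the
same role.

We use several known techniques. Our local signatures are a form of information
checking~\cite{RB89,CDDHR99,PCRR09}, with linear tags as in~\cite{BDOZ11}.
Comparing values under pads exchanged in the first round comes
from~\cite{GIKR01}, and signed pads are used in~\cite{KPR10}. Verifying a
statement through pairwise checks on the parties' views is in the spirit
of~\cite{IKOS07,AK25}. Our check splits cross terms between pairs of parties, as
in~\cite{GMW87}, and tests each product at a random point, as in~\cite{BBCGI19}.
For general MPC we use Beaver's multiplication triples~\cite{Bea91} and the
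completeness of degree two, due to Applebaum, Brakerski and
Tsabary~\cite{ABT19}.

\subsection{Our Results}

All three theorems hold against any $t<n/2$ corruptions.

\begin{theorem}\label{thm:vss}
There is a VSS protocol for $\ell$-bit secrets such that:
\begin{itemize}
\item sharing takes three rounds and reconstruction takes one;
\item each party runs in time $\poly(n,\kappa,\ell)$.
\end{itemize}
\end{theorem}

Within the same three rounds, the dealer can also prove that the shared values
satisfy any given system of quadratic equations. This gives our second result.

\begin{theorem}\label{thm:sif}
Every single-input functionality given by a Boolean circuit $\Gamma$ can be
securely computed by a protocol that:
\begin{itemize}
\item takes three rounds;
\item runs in time $\poly(n,\kappa,|\Gamma|)$.
\end{itemize}
\end{theorem}

One more round is enough when every party has an input.

\begin{theorem}\label{thm:mpc}
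Every $n$-party functionality given by a Boolean circuit $\Gamma$ can be
securely computed by a protocol that:
\begin{itemize}
\item takes four rounds;
\item runs in time $\poly(n,\kappa,|\Gamma|,2^{\depth(\Gamma)})$, which is
polynomial for $\mathrm{NC}^1$.
\end{itemize}
\end{theorem}

The round counts are optimal by the lower bounds of \cite{PCRR09},
\cite{AKP23} and~\cite{AKP20b}, respectively. The proofs of
Theorems~\ref{thm:vss} and~\ref{thm:sif} are self-contained. The proof of
Theorem~\ref{thm:mpc} uses the reduction of~\cite{ABT19}, which is the only source
of the dependence on depth.

\subsection{Our Approach}

In a three-round protocol, the dealer sends shares in round one, conflicts
surface in round two, and the dealer publishes the disputed shares in round
three. No round remains in which to complain that a published share is false.
Signatures could expose the lie. But an information-theoretic signature is
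checked with private keys, so a corrupt signer and a corrupt holder can produce
one that some honest parties accept and others reject. No round remains in which
to vote on that either. The known three-round protocols cope by keeping separate
data for exponentially many sets of parties.

We instead make the verification keys the rows of a symmetric bivariate
polynomial with values in a space of large dimension. Each party sends every
other party a private random projection of its row. An error that is visible to
one honest party is then visible to all. A corrupt party cannot invent an error,
because its row is determined by the entries it has in common with honest
parties, and they certify those entries.

When two parties are in conflict, they post their common entry in place of
certifying it. A corrupt party may post a false entry, and there is no time to
find out who lied. Our main idea is that there is no need to find out. We
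\emph{forgive} every error in the linear span of the errors at posted entries.
This span is public and has dimension at most $n^2$. All honest parties agree on
whether any other error exists, and a forger cannot steer the unknown errors into
so small a space.

To certify a common entry, we let two parties sign for each other. We call this a
\emph{link}. Its feature is that a corrupt party cannot withdraw its
certification in the last round and take its partner by surprise. We use links
twice. Links built from ordinary signatures yield signatures with agreement, and
links built from those yield the sharing protocol.

\subsection{Paper Organization}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:alg} describes
signatures, links and the three-round sharing algorithm.
Section~\ref{sec:analysis} analyzes them and proves Theorems~\ref{thm:vss}
and~\ref{thm:sif}. Section~\ref{sec:mpc} presents the four-round algorithm and
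proves Theorem~\ref{thm:mpc}. Section~\ref{sec:conclusion} lists open problems.

\section{Notation and Preliminaries}\label{sec:prelim}

We may take $t=\lfloor (n-1)/2\rfloor$. Let $T$ be the set of corrupt parties and
$H$ the set of honest parties, so $|T|\le t$ and $|H|\ge t+1$. We work in a field
$\F$ of characteristic two and size $q>n$, and identify the set $[n]$ of parties
with distinct nonzero elements of $\F$. We put $Z(x)=\prod_{i\in T}(x-i)$.

A missing or malformed message is replaced by a default message of the right
form. In particular, degree bounds and symmetry are enforced by the message
format. A party may play several roles in a protocol, in which case it runs the
program for each of them and sends messages to itself.

\subsection{Polynomials}

A \emph{row} is a univariate polynomial of degree at most $t$. A \emph{sharing} is
a symmetric polynomial $F(x,y)$ of degree at most $t$ in each variable. Its row
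$i$ is $F(i,\cdot)$, and its \emph{corrupt rows} are those with $i\in T$. The
following facts are standard.

\begin{lemma}\label{lem:poly}
\begin{enumerate}
\item[(a)] Suppose rows $f_i$ are given for at least $t+1$ parties $i$, and
$f_i(j)=f_j(i)$ for every two of them. Then there is a unique sharing $F$ with
$F(i,\cdot)=f_i$ for all these $i$.
\item[(b)] Let $k\in H\cup\{0\}$, and let $F$ be a uniform sharing subject to
$F(k,0)=w$. The distribution of the corrupt rows does not depend on $w$.
\item[(c)] Let $k\in H$, and let $F$ be a uniform sharing. Given the corrupt rows,
row $k$ is uniform among the rows whose value at each $i\in T$ is $F(i,k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), interpolate $t+1$ of the rows. The result is symmetric on a
$(t+1)\times(t+1)$ grid, and hence symmetric. Every other $f_i$ agrees with its row
$i$ at $t+1$ points. For (b), adding a multiple of $Z(x)Z(y)$ changes $F(k,0)$ by
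any desired amount and fixes the corrupt rows. For (c), a row that vanishes on
$T$ has the form $Z(y)h(y)$. It is row $k$ of the sharing
$Z(x)Z(y)\bigl(h(x)+h(y)-h(k)\bigr)/Z(k)$, whose corrupt rows are zero.
\end{proof}

\subsection{Error Probabilities}

The number of field operations in each of our protocols is bounded by a
polynomial in $n$ and the size of the instance, independently of $q$. An event
holds \emph{with high probability} (w.h.p.) if its failure probability is at most
such a polynomial divided by $q$. We may therefore take union bounds over all the
subprotocols and messages of an execution. The total error is at most
$2^{-\kappa}$ once $\log_2 q$ exceeds $\kappa$ by a logarithmic term.

We often compare two rules for accepting a message. Executions that use the same
coins and the two different rules are identical until the rules first disagree.
We may thus bound the probability of a disagreement in either execution.

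\section{Algorithm for Verifiable Sharing}\label{sec:alg}

We describe three tools in Sections~\ref{sec:sig}--\ref{sec:pub}, and the sharing
algorithm in Section~\ref{sec:share}. All subprotocols run in parallel: round one
of each is round one of the whole protocol.

\subsection{Signatures}\label{sec:sig}

A signature involves a \emph{signer} $S$ and a \emph{holder} $I$. The holder
receives a random \emph{pad} $r\in\F^m$, and can later convince other parties of
the value of any linear form $\lambda\cdot r$.

Our two kinds of signature both follow Algorithm~\ref{alg:sign}. Its parameters
are a vector space $\V$ and, for each party $v$, a linear map $A\mapsto A|_v$
defined on $\V$. We apply these maps to $\V^m$ coordinatewise. For $\Delta\in\V$ and
$B\in\V^m$ we write $r\Delta=(r_1\Delta,\dots,r_m\Delta)$ and
$\lambda\cdot B=\sum_h\lambda_hB_h$.

\begin{algorithm}[ht]
\caption{Signing a Pad}\label{alg:sign}
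\begin{itemize}
\item[] \emph{Round 1.} $S$ picks $r,r'\in\F^m$, $\Delta\in\V$ and $B,B'\in\V^m$
uniformly, and computes the \emph{tags} $M=r\Delta+B$ and $M'=r'\Delta+B'$. It
sends $(r,r',M,M')$ to $I$, and the \emph{key} $(\Delta|_v,B|_v,B'|_v)$ to each
party $v$. Let $(\Delta_v,B_v,B'_v)$ be the key that $v$ receives.
\item[] \emph{Round 2.} $I$ picks a uniform $\chi\in\F$ and broadcasts the
\emph{test}
\[(\chi,r^*,M^*)=(\chi,\ \chi r+r',\ \chi M+M').\]
$S$ is \emph{satisfied} if the broadcast $r^*,M^*$ are correct for the broadcast
$\chi$. Party $v$ is \emph{alarmed} if $M^*|_v\ne r^*\Delta_v+\chi B_v+B'_v$.
\item[] \emph{Opening} (round 3 or later). The opening of a form $\lambda\in\F^m$ is
$(\omega,\tau)=(\lambda\cdot r,\ \lambda\cdot M)$.
\end{itemize}
\end{algorithm}

The \emph{error at $v$} of a purported opening $(\omega,\tau)$ of $\lambda$ is
\[
e_v=\tau|_v-\omega\Delta_v-\lambda\cdot B_v .
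\]
In a \emph{local signature}, $\V=\F^n$ and $A|_v$ is coordinate $v$ of $A$. An
opening is sent privately to a receiver $v$, who accepts it if $v$ is alarmed or
$e_v=0$.

A signature is \emph{complete} if, w.h.p., honest receivers accept all openings
formed by an honest holder from the data it received. It is \emph{sound} if,
w.h.p., when the signer is honest and satisfied, no honest receiver accepts an
opening with $\omega\ne\lambda\cdot r$.

\subsection{Links}

A link joins two parties $u$ and $v$. After round one they hold inputs
$X_u,X_v\in\F^m$, which ought to be equal. The link lets either party prove linear
statements about its input, in a way that binds it to its partner's input.
Algorithm~\ref{alg:link} gives the details. We call a link local or public
according to the kind of signature it uses.

\begin{algorithm}[ht]
\caption{Link Between $u$ and $v$}\label{alg:link}
{\small
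\begin{itemize}
\item[] \emph{Round 1.} Party $u$ signs a pad $r_u$ with holder $v$, and $v$ signs a
pad $r_v$ with holder $u$.
\item[] \emph{Round 2.} Besides the tests, $u$ broadcasts $(X_u+r_u,\,X_u+r_v)$ and
$v$ broadcasts $(X_v+r_u,\,X_v+r_v)$. A coordinate is \emph{disputed} if the two
broadcasts differ there, in either component. On the other coordinates, call the
common broadcast $(Y_u,Y_v)$.
\item[] \emph{Round 3.} A party that is not satisfied as a signer \emph{objects} by
broadcast, and opens every coordinate of its partner's pad to everyone.

A coordinate is \emph{broken} if it is disputed or both parties object.
\item[] \emph{Proof of $\lambda$ by $u$} (round 3 or later; symmetric for $v$).
Party $u$ opens $\lambda$ on the pad $r_v$. Let $\omega$ be the value it states. If
$\lambda$ involves a broken coordinate, the receiver's \emph{result} is $\bot$. If
$\lambda=0$, it is $0$. Otherwise:
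\begin{enumerate}
\item If $v$ did not object, the result is $\lambda\cdot Y_v-\omega$ if the opening
is accepted, and $\bot$ if not.
\item If $v$ objected and all its openings of the coordinates of $r_u$ are
accepted, with values $\tilde r$, the result is $\lambda\cdot(Y_u-\tilde r)$.
\item If $v$ objected and one of those openings is rejected, the result is
$\lambda\cdot Y_v-\omega$.
\end{enumerate}
\end{itemize}}
\end{algorithm}

We say that a party \emph{doubts} a coordinate if the coordinate is disputed or
the party itself objects. A party knows its doubts at the end of round two, and
\emph{both parties doubt every broken coordinate}. An affine form is proved by
proving its linear part.

\subsection{Public Signatures}\label{sec:pub}

Put $d=n^2+1$ and $N=d^2$. In a \emph{public signature}, $\V$ is the space of
$N$-tuples of sharings, and $A|_u=A(u,\cdot)$. Arrange the part $(\Delta_u,B_u)$ of
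$u$'s key as an $N\times(1+m)$ matrix $K_u(y)$ of polynomials. For an opening
$(\omega,\tau)$ of $\lambda$, let $\Lambda$ be the column vector $(\omega,\lambda)$.
The error at $u$ is now a polynomial with values in $\F^N$:
\[
e_u(v)=\tau(u,v)-K_u(v)\Lambda .
\]
Openings are broadcast. We also allow an opening to be computed from broadcasts
and from the verdicts on other public openings. Algorithm~\ref{alg:pub} gives the
rule for accepting.

\begin{algorithm}[ht]
\caption{Public Signature}\label{alg:pub}
{\small
\begin{itemize}
\item[] Run Algorithm~\ref{alg:sign}. Every two parties $u\ne v$ also run a local
link, with inputs $K_u(v)$ and $K_v(u)$.
\item[] \emph{Round 3.} Each party $u$ does the following.
\begin{enumerate}
\item For each $v\in[n]$, it \emph{posts} (broadcasts) $K_u(v)$ if it is alarmed, or
if $v\ne u$ and it doubts some coordinate of its link with $v$.
\item For each party $j$, it picks a fresh uniform $\rho\in\F^{d\times N}$ and
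privately sends $j$ the \emph{report} $(\rho,R)$, where $R(y)=\rho K_u(y)$. For each
$v\ne u$ for which it did not post, it proves to $j$ all entries of $\rho K_u(v)$ on
its link with $v$.
\end{enumerate}
\item[] \emph{Validity.} Party $j$ considers $u$'s report \emph{valid} if for every
$v\ne u$, either $u$ posted a matrix $Q$ for $v$ and $R(v)=\rho Q$, or $u$ did not
post for $v$ and the proofs have result $R(v)$.
\item[] \emph{Verdict on an opening.} Let
\[W=\operatorname{span}\{\tau(u,v)-Q\Lambda:\ u\text{ posted }Q\text{ for }v\}
\subseteq\F^N .\]
Party $j$ accepts if $\rho\,\tau(u,v)-R(v)\Lambda\in\rho W$ for every $u$ that sent it
a valid report $(\rho,R)$, and every $v\in[n]$.
\end{itemize}}
\end{algorithm}

\subsection{Our Algorithm}\label{sec:share}

Any number of parties may act as dealers at the same time. Each dealer $D$ has a
public list of \emph{slots} $\sigma$. Each slot has a public \emph{keeper}
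$k(\sigma)\in\{0\}\cup[n]$, who is to learn its value; keeper $0$ means nobody.
There is also a public list of \emph{equations} $a(w)\,b(w)=c(w)$, where $a,b,c$ are
affine forms in the values $w=(w_\sigma)$ of $D$'s slots. An honest dealer holds a
solution $w$.

The value $w_\sigma$ is stored as $F_\sigma(k(\sigma),0)$ in a sharing $F_\sigma$. For
an affine form $a$, we write $a(x)$ for the row obtained by substituting
$F_\sigma(x,k(\sigma))$ for each $w_\sigma$. Its constant term is $a(w)$, and party
$i$ can compute $a(i)$ from its own rows.

The dealer prepares a \emph{packet} $X_i$ for each party $i$, as in
Algorithm~\ref{alg:dealer}. The packets satisfy a public list of \emph{checks}. A
check has two \emph{ends} $i$ and $j$, possibly equal. It has the form
$\alpha\beta=\mu+\nu$, where $\alpha,\mu$ are affine forms in $X_i$ and $\beta,\nu$ are
affine forms in $X_j$. A linear condition is a check with $\alpha=\beta=0$.

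\begin{algorithm}[ht]
\caption{Dealer's Packets}\label{alg:dealer}
{\small
\begin{enumerate}
\item For each slot $\sigma$, pick a uniform sharing $F_\sigma$ with
$F_\sigma(k(\sigma),0)=w_\sigma$. Put $f_{\sigma,i}=F_\sigma(i,\cdot)$ in $X_i$. The
checks are $f_{\sigma,i}(j)=f_{\sigma,j}(i)$ for all $i,j$.
\item For each equation $ab=c$, pick $U(x,y)$ and $V(x,y)$, of degree at most $t$ in
each variable, uniformly subject to
\begin{equation}\label{eq:uv}
U(x,y)+V(x,y)=a(x)b(y),\qquad U(x,0)+V(0,x)=c(x).
\end{equation}
Put $U(i,\cdot)$ and $V(\cdot,i)$ in $X_i$. The checks are $a(i)b(j)=U(i,j)+V(i,j)$
for all $i,j$, and $U(i,0)+V(0,i)=c(i)$ for all $i$.
\item For each check, pick uniform $\alpha',\beta',\mu',\mu''\in\F$ and set
\[
\tilde\alpha(z)=\alpha+\alpha'z,\quad \tilde\beta(z)=\beta+\beta'z,\quad
\tilde\mu(z)=\mu+\mu'z+\mu''z^2,\quad \tilde\nu=\tilde\alpha\tilde\beta-\tilde\mu .
\]
Put the nonconstant coefficients of $\tilde\alpha,\tilde\mu$ in $X_i$, and those of
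$\tilde\beta,\tilde\nu$ in $X_j$. The parties take the constant terms to be
$\alpha,\mu,\beta,\nu$, evaluated on their own packets.
\item For each slot $\sigma$ and each $j\ne i$, put in $X_i$ a uniform vector, the
\emph{seal} $(\sigma,j)$, whose length is that of one opening of a public signature.
\end{enumerate}}
\end{algorithm}

The system~\eqref{eq:uv} is solvable because $a(0)b(0)=c(0)$: take
$U(x,y)=c(x)-a(0)b(x)$ and $V=a(x)b(y)-U$. The length of a seal is $1+\dim\V$, which
depends only on $n$.

Algorithm~\ref{alg:share} is the sharing protocol. Step 4 of its third round deals
with a problem of timing. A party $k$ does not know in advance whether the dealer
is about to publish $j$'s packet. So $k$ encrypts a proof of the entry that it has
in common with $j$, and the dealer must release the decryption key if it does
publish.

\begin{algorithm}[htp]
\caption{Sharing Protocol}\label{alg:share}
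{\small
\begin{itemize}
\item[] \emph{Round 1.} Each dealer $D$ sends $X_j$ to each party $j$. Two families
of public links start.
\begin{itemize}
\item The \emph{dealer link} of $D$ and $j$ has as inputs the packet sent and the
packet received.
\item The \emph{peer link} of $k\ne j$ has one coordinate for each slot $\sigma$ of
each dealer. The inputs are $f_{\sigma,k}(j)$ and $f_{\sigma,j}(k)$, taken from the
received packets.
\end{itemize}
\item[] \emph{Round 2.} Each party $i$ broadcasts a uniform $z_i\in\F\setminus\{0\}$.

Let $C_D$ be the set of $j$ for which $D$ doubts some coordinate of their dealer
link. The dealer knows $C_D$ now, and everyone knows it after round 3.
\item[] \emph{Round 3.} For each dealer $D$, do the following, skipping proofs on any
dealer link that has a disputed coordinate.
\begin{enumerate}
\item $D$ publishes $X_j$ for each $j\in C_D$. A check with exactly one end in $C_D$
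now says that a public affine form in the other end's packet is zero. $D$ proves
this form on that dealer link.
\item For each check with ends $i,j$, party $i$ proves
$\tilde\alpha(z_i),\tilde\mu(z_i)$ and party $j$ proves
$\tilde\beta(z_i),\tilde\nu(z_i)$, on their dealer links.
\item For each slot $\sigma$ of $D$, if $k$ doubts coordinate $\sigma$ of its peer link
with $j$, then $k$ proves $f_{\sigma,k}(j)$ on its dealer link.
\item For each slot $\sigma$ of $D$ that is undisputed on the peer link of $k$ and
$j$, party $k$ forms the proof of that coordinate on the peer link, adds its seal
$(\sigma,j)$, and broadcasts the sum. If $j\in C_D$ and $k\notin C_D$, then $D$ proves
all coordinates of that seal on its dealer link with $k$.
\end{enumerate}
\item[] \emph{Disqualification.} $D$ is \emph{disqualified} if any of the following
occurs. Otherwise it \emph{survives}.
\begin{enumerate}
\item[(i)] A check with both ends in $C_D$ fails on the published packets.
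\item[(ii)] A proof required of $D$ has result $\bot$, or a proof in step 1 has a
nonzero result.
\item[(iii)] For a check with no end in $C_D$, the four results of step 2 are not
$\bot$ and violate $\tilde\alpha\tilde\beta=\tilde\mu+\tilde\nu$.
\item[(iv)] A slot of $D$ is broken on the peer link of some $k,j\notin C_D$, and
their two results from step 3 are different and not $\bot$.
\end{enumerate}
\item[] \emph{Conviction.} Let $\sigma$ be a slot of a surviving dealer $D$, let
$k\notin C_D$, and let $j\ne k$. If $\sigma$ is broken on their peer link, the
\emph{declared entry} $p_\sigma(k,j)$ is the result of $k$'s proof in step 3. If it
is unbroken and $j\in C_D$, then $p_\sigma(k,j)$ is the result of $k$'s proof in step
4, after the seal proved by $D$ is subtracted. Otherwise nothing is declared.

Party $k$ is \emph{convicted} if some declared entry $p_\sigma(k,j)$ is $\bot$, or has
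$j\in C_D$ and differs from the published $f_{\sigma,j}(k)$.
\end{itemize}}
\end{algorithm}

The \emph{final packet} of $j$ from $D$ is the published packet if $j\in C_D$, and
the received packet if $j\in H\setminus C_D$. Note that if $j\notin C_D$, then no
coordinate of its dealer link is broken.

Lastly, Algorithm~\ref{alg:show} reveals linear combinations of the sharings, which
may come from different dealers. A combination $\sum_\sigma\lambda_\sigma F_\sigma$ is
\emph{admissible for $k$} if every slot in it belongs to a surviving dealer $D$ with
$k\notin C_D$. A party can show a row as early as round three, before it knows
whether the combination is admissible. The outcome is used only if it is.

\begin{algorithm}[ht]
\caption{Showing a Row and Reconstructing $\sum_\sigma\lambda_\sigma F_\sigma$}
\label{alg:show}
{\small
\begin{itemize}
\item[] \emph{Showing} (round 3 or 4). Party $k$ broadcasts
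$g=\sum_\sigma\lambda_\sigma f_{\sigma,k}$, using the rows it received. On its peer
link with each $j\ne k$, it proves $\lambda$ restricted to the undisputed
coordinates. Let $s_j$ be the result, or $0$ if both $k$ and $j$ objected on that
link. The row is \emph{accepted} if $k$ is not convicted and, for all $j\ne k$,
\begin{equation}\label{eq:show}
s_j\ne\bot\qquad\text{and}\qquad
g(j)=s_j+\sum_{\sigma\text{ broken}}\lambda_\sigma\,p_\sigma(k,j).
\end{equation}
\item[] \emph{Reconstructing} (round 4; slots of surviving dealers only). Each party
$k$ shows its row of the part of the combination that is admissible for it. To
each accepted row, add the corresponding combination of $k$'s published rows for
the remaining slots. Interpolate $t+1$ of the resulting rows.
\end{itemize}}
\end{algorithm}

\section{Analysis of Algorithm for Verifiable Sharing}\label{sec:analysis}

We analyze the tools in the order in which they were built. The first three lemmas
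hold inside any larger protocol in which honest parties use the internal data of
the tool only as prescribed. Verdicts and results may be used freely, and so may
the pad of a signature.

\begin{lemma}\label{lem:sign}
Algorithm~\ref{alg:sign} has the following properties.
\begin{enumerate}
\item[(a)] Let $I$ and $v$ be honest. Except with probability $1/q$, either $v$ is
alarmed or $e_v=0$ for every opening formed by $I$.
\item[(b)] If $S$ is honest and satisfied, then no honest $v$ is alarmed, and
\begin{equation}\label{eq:err}
e_v=(\tau-\lambda\cdot M)|_v-(\omega-\lambda\cdot r)\,\Delta|_v .
\end{equation}
\end{enumerate}
Moreover, local signatures are complete and sound.
\end{lemma}
\begin{proof}
From the data that $I$ and $v$ received, define $E=M|_v-r\Delta_v-B_v$ and
$E'=M'|_v-r'\Delta_v-B'_v$. These are fixed before $\chi$ is chosen, and $v$ is
alarmed unless $\chi E+E'=0$. If $E\ne0$, this equation holds for at most one $\chi$.
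If $E=0$, then $e_v=\lambda\cdot E=0$. This proves (a), and with it the completeness
of local signatures. Part (b) follows by substitution.

For soundness, let $S$ and $v$ be honest and let $S$ be satisfied. Satisfaction is
decided before $v$ makes any use of its key. Change $v$'s rule so that it rejects
whenever $\omega\ne\lambda\cdot r$. By~\eqref{eq:err}, its verdicts no longer depend on
$\Delta|_v$. Since $B|_v$ and $B'|_v$ are uniform, $\Delta|_v$ is independent of
$r,r',M,M'$ and of the other keys. It is therefore independent of all the openings
sent in this execution. By~\eqref{eq:err}, each opening with
$\omega\ne\lambda\cdot r$ has $e_v=0$ with probability $1/q$.
\end{proof}

\begin{lemma}\label{lem:link}
Consider a link whose signatures are complete and sound. W.h.p., the following hold
for every proof of a form $\lambda$ by $u$ and every honest receiver.
\begin{enumerate}
\item[(a)] If $u$ is honest and $\lambda$ involves no broken coordinate, the result is
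$\lambda\cdot X_u$.
\item[(b)] If $v$ is honest, the result is $\lambda\cdot X_v$ or $\bot$.
\end{enumerate}
In addition, the following always holds.
\begin{enumerate}
\item[(c)] If $u$ and $v$ are both honest, then neither objects, and the disputed
coordinates are those where $X_u$ and $X_v$ differ. All messages of the link, except
those from a signer to its holder, can be efficiently generated with exactly the
right distribution from $X_u-X_v$ and the values being proved.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a) and (b) we may assume that $\lambda\ne0$ and that it involves no broken
coordinate. In particular, at most one party objected. All equalities of vectors
below are on the undisputed coordinates.

(a) We have $Y_u=X_u+r_u$ and $Y_v=X_u+r_v$, where $r_v$ is the pad as $u$ received it,
and $\omega=\lambda\cdot r_v$. The opening is accepted by completeness, so cases 1 and
3 of Algorithm~\ref{alg:link} give $\lambda\cdot X_u$. In case 2, $u$ did not object
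and hence is satisfied. Soundness gives $\tilde r=r_u$, and the result is again
$\lambda\cdot X_u$.

(b) We have $Y_u=X_v+r_u$ and $Y_v=X_v+r_v$, where $r_u$ is the pad as $v$ received it.
If $v$ did not object, it is satisfied, so an accepted opening has
$\omega=\lambda\cdot r_v$. If $v$ objected, completeness puts us in case 2 with
$\tilde r=r_u$. Either way, a result other than $\bot$ equals $\lambda\cdot X_v$.

(c) The first sentence is immediate. For each signature, the data $\Delta,B,B'$ are
independent of the pad, so we sample them as prescribed. Because of $r'$, the vector
$r^*$ is uniform and independent of the pad. The remaining parts of tests and
openings are
\[
M^*=r^*\Delta+\chi B+B',\qquad \tau=\omega\Delta+\lambda\cdot B .
\]
The broadcast $(X_u+r_u,X_u+r_v)$ is uniform, and together with $X_u-X_v$ it determines
$v$'s broadcast. In a proof by $u$ we have $\omega=\lambda\cdot Y_v-\lambda\cdot X_u$,
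and similarly for $v$. The additional messages of Algorithm~\ref{alg:pub} are computed
from the keys and the test, without the pad.
\end{proof}

The next lemma is the heart of the paper. Its agreement property holds even when
the signer and the holder are both corrupt.

\begin{lemma}\label{lem:pub}
W.h.p., all honest parties reach the same verdict on every opening of a public
signature. Public signatures are complete and sound.
\end{lemma}
\begin{proof}
There are at most $n^2$ posts, so $\dim W\le n^2=d-1$. Define the \emph{ideal rule} to
accept an opening exactly when
\begin{equation}\label{eq:ideal}
e_u(v)\in W\qquad\text{for all }u\in H\text{ and }v\in[n].
\end{equation}
This rule does not depend on the receiver.

\smallskip\noindent\emph{Agreement.} Consider the execution in which all verdicts on
public signatures follow the ideal rule. In it, all honest parties examine the same
openings, and a report from one honest party to another influences nothing else. We
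show that w.h.p.\ the real rule gives the same answer at each honest $j$. We may
assume the conclusions of Lemma~\ref{lem:link} for the local links.

Suppose \eqref{eq:ideal} fails, say $e_u(v)\notin W$ with $u\in H$. Party $u$ posts for
every partner with whom it has a broken coordinate. So its report $(\rho,R)$ to $j$ is
valid, by Lemma~\ref{lem:link}(a). The matrix $\rho$ is independent of $e_u(v)$ and $W$.
Given the restriction of $\rho$ to $W$, the vector
$\rho\,e_u(v)=\rho\,\tau(u,v)-R(v)\Lambda$ is uniform in $\F^d$. It lies in $\rho W$ with
probability at most $1/q$, and otherwise $j$ rejects.

Now suppose \eqref{eq:ideal} holds. Honest reports clearly give $j$ no reason to
reject. Let $(\rho,R)$ be a valid report from a corrupt party $u$, and put
\[
\psi(y)=\rho\,\tau(u,y)-R(y)\Lambda .
\]
Let $v\in H$. If $u$ posted $Q$ for $v$, then $\psi(v)=\rho(\tau(u,v)-Q\Lambda)$, which
lies in $\rho W$ by the definition of $W$. If $u$ did not post for $v$, then
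$R(v)=\rho K_v(u)$ by Lemma~\ref{lem:link}(b). Since $\tau$ is symmetric, this gives
$\psi(v)=\rho\,e_v(u)$, which lies in $\rho W$ by~\eqref{eq:ideal}. Modulo $\rho W$, the
polynomial $\psi$ thus has degree at most $t$ and at least $t+1$ zeros. Hence
$\psi(v)\in\rho W$ for every $v$, and $j$ accepts.

It remains to show that the ideal rule is complete and sound. From now on we omit the
reports sent to honest parties, since this rule does not use them.

\smallskip\noindent\emph{Completeness.} Let $I$ be honest and $u\in H$. By
Lemma~\ref{lem:sign}(a), w.h.p.\ either $e_u=0$ or $u$ is alarmed. An alarmed $u$ posts
$K_u(v)$ for every $v$, which puts every $e_u(v)$ in $W$.

\smallskip\noindent\emph{Soundness.} Let $S$ be honest and satisfied. Change the ideal
rule for this signature so that it rejects whenever $\omega\ne\lambda\cdot r$.
By~\eqref{eq:err}, the verdicts then depend only on $r$, $M$, the openings and the
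posts.

Fix in advance the matrices $\rho$ that honest parties send to corrupt parties. There
are at most $n^2$ of them, so their common kernel $\mathcal N$ has dimension at least
$N-n^2d=d$. For $\gamma\in\mathcal N$, let $A=\gamma Z(x)Z(y)\in\V$, and consider the
shift
\[
(\Delta,\ B,\ B')\ \longmapsto\ (\Delta+A,\ B-rA,\ B'-r'A).
\]
It preserves the distribution of the signer's choices. It also leaves unchanged the
tags, the corrupt parties' keys, the matrices $K_u(v)$ with $u\in H$ and $v\in T$, and
the reports sent to corrupt parties. No honest party is alarmed, and two honest
parties have equal inputs to their link. So honest parties post only for corrupt
partners. By Lemma~\ref{lem:link}(c), a link between honest parties can be generated
from the values proved on it, and those are determined by the reports.

The joint distribution of $r$, $M$, the posts and the openings is therefore the same
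before and after the shift. Fix $u\in H$. Since $Z(u)\ne0$, the conditional distribution
of $\Delta(u,u)$ given these data is invariant under translation by $\mathcal N$.
By~\eqref{eq:err}, the same is true of $e_u(u)$ for any opening with
$\omega\ne\lambda\cdot r$. The data determine $W$. Hence $e_u(u)\in W$ with probability at
most $|W|/|\mathcal N|\le1/q$, and so w.h.p.\ the ideal rule also rejects all such
openings.
\end{proof}

It follows that Lemma~\ref{lem:link} applies to public links, and that w.h.p.\ all honest
parties obtain the same result from every proof on them. They therefore agree on every
decision in Algorithms~\ref{alg:share} and~\ref{alg:show}. We assume these events in the
next two proofs.

\begin{lemma}\label{lem:commit}
W.h.p., the following hold for every dealer $D$.
\begin{enumerate}
\item[(a)] If $D$ is honest, then it survives and $C_D\subseteq T$.
\item[(b)] If $D$ survives, then for each of its slots there is a unique sharing
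$F^*_\sigma$ that agrees with the rows in the final packets of $H\cup C_D$. The values
$w^*_\sigma=F^*_\sigma(k(\sigma),0)$ satisfy all of $D$'s equations. If $D$ is honest, then
$F^*_\sigma=F_\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The inclusion follows from Lemma~\ref{lem:link}(c), and in fact always holds. The
dealer's own proofs give the true values, by Lemma~\ref{lem:link}(a). Its partners' proofs
on the dealer links give the true values or $\bot$, by Lemma~\ref{lem:link}(b). The true
packets satisfy every check, so none of (i)--(iv) occurs.

(b) We claim that the final packets satisfy every check with both ends in $H\cup C_D$. If
both ends are in $C_D$, this is rule (i). If exactly one is, then the other end is honest.
By Lemma~\ref{lem:link}(b), the dealer's proof in step 1 gives $\bot$ or the value of the
form on the packet that this party received. So rule (ii) enforces the check.

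If neither end is in $C_D$, both are honest. Their packets define the polynomial
$\tilde\alpha\tilde\beta-\tilde\mu-\tilde\nu$, of degree at most two, before $z_i$ is
chosen. If the check fails, this polynomial has a nonzero constant term, so it vanishes at
$z_i$ with probability at most $2/(q-1)$. The results of step 2 are the true evaluations, by
Lemma~\ref{lem:link}(a). Thus w.h.p.\ rule (iii) enforces the check, and the claim follows.

The sharings $F^*_\sigma$ now exist by Lemma~\ref{lem:poly}(a). For an honest dealer they
equal $F_\sigma$, by uniqueness. Consider an equation $ab=c$, and form $a(x),b(x),c(x)$ from
the $F^*_\sigma$. Fix $t+1$ honest parties. Interpolate their polynomials $U(i,\cdot)$ to a
bivariate $U$, and their polynomials $V(\cdot,i)$ to a bivariate $V$. The checks say that the
first identity in~\eqref{eq:uv} holds on a $(t+1)\times(t+1)$ grid and the second holds at
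$t+1$ points. So both hold identically, and $c(0)=U(0,0)+V(0,0)=a(0)b(0)$.
\end{proof}

We next show that even a corrupt party in league with a corrupt dealer is bound to its
correct row.

\begin{lemma}\label{lem:show}
W.h.p., the following holds whenever $k$ shows its row of a combination
$G=\sum_\sigma\lambda_\sigma F^*_\sigma$ that is admissible for it. If $k$ is honest, the row is
accepted. If the row is accepted, it equals $G(k,\cdot)$. Consequently, reconstruction gives
every honest party the correct sharing.
\end{lemma}
\begin{proof}
Throughout, $\sigma$ is a slot of a surviving dealer $D$ with $k\notin C_D$.

Let $k$ be honest. The row it received is $F^*_\sigma(k,\cdot)$, so $g=G(k,\cdot)$. We claim
that each of its declared entries $p_\sigma(k,j)$ equals $F^*_\sigma(k,j)$. If $\sigma$ is broken,
then $k$ doubts it and gives the proof in step 3, so Lemma~\ref{lem:link}(a) applies. If
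$\sigma$ is unbroken and $j\in C_D$, then rule (ii) and Lemma~\ref{lem:link}(b) show that $D$
proved the very seal that $k$ received. The unsealed proof is therefore the one that $k$
formed, and Lemma~\ref{lem:link}(a) applies again. Published rows agree with $F^*_\sigma$, so
$k$ is not convicted. Finally $s_j=\sum_{\sigma\text{ unbroken}}\lambda_\sigma F^*_\sigma(k,j)$
by Lemma~\ref{lem:link}(a), so \eqref{eq:show} holds.

Now let $k$ be corrupt, and suppose its row is accepted. Then $k$ is not convicted. Fix
$j\in H$. There are four cases for a coordinate $\sigma$ of their peer link.
\begin{itemize}
\item \emph{Broken, $j\in C_D$.} The declared entry equals the published one, which is
$F^*_\sigma(j,k)$.
\item \emph{Broken, $j\notin C_D$.} Party $j$ also doubts $\sigma$, and its proof in step 3 has
result $F^*_\sigma(j,k)$. By rule (iv), $k$'s declared entry has the same value.
\item \emph{Unbroken, $j\notin C_D$.} The packet that $j$ received is final, so $j$'s input to
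the link is $F^*_\sigma(j,k)$.
\item \emph{Unbroken, $j\in C_D$.} The declared entry is not $\bot$, so it equals $j$'s input to
the link, by Lemma~\ref{lem:link}(b). It also equals the published entry. So $j$'s input is
again $F^*_\sigma(j,k)$.
\end{itemize}
By Lemma~\ref{lem:link}(b), $s_j$ is the sum, over the unbroken coordinates, of
$\lambda_\sigma$ times $j$'s input. So \eqref{eq:show} gives $g(j)=G(j,k)=G(k,j)$. This holds for
at least $t+1$ parties $j$, and hence $g=G(k,\cdot)$.

In reconstruction, at least $t+1$ rows are accepted. All accepted rows and all published rows
are correct, so the interpolation is correct.
\end{proof}

We turn to privacy. The \emph{honest part} of a combination $\sum_\sigma\lambda_\sigma F_\sigma$
is the sum over the slots of honest dealers.

\begin{lemma}\label{lem:sim}
Fix the sharings $F_\sigma$ of the honest dealers. There is a polynomial-time algorithm that
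plays the honest parties in Algorithms~\ref{alg:share} and~\ref{alg:show}, given only:
\begin{itemize}
\item the corrupt rows of these sharings; and
\item whenever an honest party $k$ shows a row, row $k$ of the honest part of the combination.
\end{itemize}
It generates the adversary's view, the honest parties' decisions, and their packets from
corrupt dealers, with exactly the real joint distribution.
\end{lemma}
\begin{proof}
We first sample the corrupt parties' packets from an honest dealer, together with the values
that honest parties prove in step 2.

Consider an equation $ab=c$. We know $a(x),b(x),c(x)$ on $T$. Choose rows
$\hat a,\hat b,\hat c$ that agree with them on $T$ and vanish at $0$, and sample $U,V$ for these
rows instead. To see that this gives the right distribution, put
\begin{align*}
h(x)&=(\hat c-c)(x)-(\hat a-a)(x)\,b(0),\\
U_0(x,y)&=(\hat a-a)(x)\,b(y)+h(x)Z(y)/Z(0),\\
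V_0(x,y)&=\hat a(x)\,(\hat b-b)(y)-h(x)Z(y)/Z(0).
\end{align*}
The row $h$ vanishes on $T$, and $h(0)=a(0)b(0)-c(0)=0$. Hence
\[
U_0+V_0=\hat a(x)\hat b(y)-a(x)b(y),\qquad U_0(x,0)+V_0(0,x)=(\hat c-c)(x).
\]
Adding $(U_0,V_0)$ is thus a bijection from the solutions of~\eqref{eq:uv} for $a,b,c$ to those
for $\hat a,\hat b,\hat c$. It does not change the corrupt packets, since
$U_0(i,\cdot)=V_0(\cdot,i)=0$ for $i\in T$.

Next consider the polynomials attached to a check. If both ends are corrupt, we know the
constant terms and sample as the dealer would. If exactly one end is corrupt, its three
nonconstant coefficients are uniform, and are independent of the slope of the honest end's
linear polynomial. As $z_i\ne0$, the value of that linear polynomial at $z_i$ is uniform. The
honest end's other value is determined by $\tilde\alpha\tilde\beta=\tilde\mu+\tilde\nu$. If
neither end is corrupt, $\tilde\alpha(z_i),\tilde\beta(z_i),\tilde\mu(z_i)$ are independent and
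uniform, and they determine $\tilde\nu(z_i)$. The seals in corrupt packets are uniform.

We now know the honest input to every link that has a corrupt end, since it is determined by
packets sent to or by corrupt parties. We run these links as prescribed. For a link with two
honest ends we use Lemma~\ref{lem:link}(c). The difference of the inputs is known: it is zero,
except on peer coordinates that belong to corrupt dealers. Every value proved about a corrupt
dealer's packet is also known. It remains to supply the messages that concern an honest dealer
$D$, for which $C_D\subseteq T$.
\begin{itemize}
\item In step 1, the published packets are corrupt packets, and the forms proved have value
zero.
\item Step 2 was treated above.
\item In step 3, an honest $k$ doubts a slot of $D$ only on a link with a corrupt $j$. The value
proved is then $F_\sigma(j,k)$, which we know.
\item In step 4, let $k$ be honest. If $j$ is corrupt, we choose the seal ourselves and form the
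proof as prescribed. If $j$ is honest, the seal is never proved, so we broadcast a uniform
vector.
\item When an honest $k$ shows a row, the given row and the packets from corrupt dealers
determine $g$. On a link with an honest $j$, all slots of honest dealers are undisputed. Their
contribution to the value proved is therefore the given row evaluated at $j$.
\end{itemize}
Finally, we hold all the honest parties' keys and reports, so we can compute their decisions.
\end{proof}

We can now prove the first two theorems.

\begin{proof}[Proof of Theorem~\ref{thm:vss}]
Take $q\ge2^\ell$ and encode secrets as field elements, decoding any other element as a default
secret. Run Algorithm~\ref{alg:share} with one dealer, one slot with keeper $0$, and no
equations. If the dealer is disqualified, everyone outputs the default secret. Otherwise the
parties reconstruct the sharing in one round and output its value at $(0,0)$.

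By Lemma~\ref{lem:commit}, w.h.p.\ the honest views after round three determine $F^*(0,0)$, and
this is the secret if the dealer is honest. By Lemma~\ref{lem:show}, all honest parties output
it. By Lemma~\ref{lem:sim}, the adversary's view of the sharing phase can be generated from the
corrupt rows, and by Lemma~\ref{lem:poly}(b) these are independent of the secret.

It remains to bound the cost, which we do for a general instance with $s$ slots and equations.
A local link of length $m$ uses $O(n^2m)$ field elements, including objections. A public
signature of length $m$ has $\dim\V=O(n^6)$, and uses $O(n^2)$ local links of length $O(n^4m)$
and $n^2$ reports. It takes $O(n^8m)$ field elements in all, and each opening takes $O(n^6)$.
Algorithm~\ref{alg:share} uses $O(n^2)$ public links. Their lengths, and the number of proofs on
them, are at most $s\cdot\poly(n)$. All local computation is linear algebra and polynomial
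evaluation. The total time is therefore $\poly(n,s,\log q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sif}]
The party with the input is the only dealer. It has a slot with keeper $0$ for each wire of
$\Gamma$, and a slot with keeper $k$ for each output bit of party $k$. The equations say that each
input wire satisfies $w\cdot w=w$, that each gate is computed correctly, and that each output slot
equals its wire. After round three, party $k$ outputs the constant terms of its final rows for the
slots it keeps. If the dealer is disqualified, $k$ outputs its part of $\Gamma(0,\dots,0)$.

If the dealer is corrupt, the simulator runs the honest parties, who have no inputs. It computes
$w^*$ and submits the values of the input wires, or zeros if the dealer is disqualified. By
Lemma~\ref{lem:commit}(b), w.h.p.\ the real and ideal outputs coincide.

If the dealer is honest, the simulator learns the values of the slots with corrupt keepers from
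the trusted party. It samples sharings of these values, and sharings of zero for all other slots.
By Lemma~\ref{lem:poly}(b), the corrupt rows have the right distribution, and the simulator passes
them to the algorithm of Lemma~\ref{lem:sim}. By Lemma~\ref{lem:commit}, w.h.p.\ the real honest
outputs are correct. The cost was bounded in the previous proof.
\end{proof}

\section{Algorithm for General Functionalities}\label{sec:mpc}

We now let every party have an input. The following result reduces the task to polynomials of
degree two.

\begin{proposition}[Applebaum, Brakerski and Tsabary~\cite{ABT19}]\label{prop:abt}
Let $f$ be an $n$-party functionality given by a Boolean circuit $\Gamma$. There is a functionality
$\Phi$, each of whose output bits is a polynomial of degree at most two over $\F_2$ in its input
bits, such that $f$ is securely computed by a protocol consisting of local computation, one call to
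a trusted party for $\Phi$, and further local computation. Security is statistical, with guaranteed
output delivery, against an active adversary that corrupts $t<n/2$ parties. The size of $\Phi$ and
the running time are $\poly(n,\kappa,|\Gamma|,2^{\depth(\Gamma)})$.
\end{proposition}

We may assume that all outputs of $\Phi$ go to everyone, since a private output can be masked with
a random bit supplied by its recipient. As $x=x\cdot x$ for a bit $x$, we can write output number
$o$ as
\[
\Phi_o=c_o+\sum_{(x,x')\in\Pi_o}x\,x' ,
\]
where $\Pi_o$ is a list of pairs of input bits, called \emph{terms}. Since $n\ge2t+1$, there are
constants $L_1,\dots,L_n$ such that $h(0)=\sum_kL_kh(k)$ whenever $\deg h\le2t$.

The plan is to give each party $k$ a Shamir share $x_k$ of every input bit $x$, so that
$xx'=\sum_kL_kx_kx'_k$. Party $k$ deals its own multiplication triples, and these turn $x_kx'_k$
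into a linear expression. This ordinarily costs an extra round, in which masked factors are
revealed. We save that round because $k$ knows the masked factors and can show them during round
three.

Algorithm~\ref{alg:mpc} gives the details. We write $[w]$ for the sharing of the slot with value
$w$. Constants are treated as constant sharings, known to everyone.

\begin{algorithm}[htp]
\caption{Four-Round Protocol for $\Phi$}\label{alg:mpc}
{\small
\begin{itemize}
\item[] \emph{Rounds 1--3.} Run Algorithm~\ref{alg:share} with every party $D$ as a dealer of the
following slots.
\begin{enumerate}
\item For each input bit $x$ of $D$: the values $x,x_1,\dots,x_n$ at $0,1,\dots,n$ of a uniform row
with constant term $x$, with keepers $0,1,\dots,n$. The equations say that $x\cdot x=x$ and that
these values lie on a row.
\item For each term: uniform values $\xi,\eta$ and their product $\zeta$, all with keeper $D$. The
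equation is $\xi\eta=\zeta$.
\item For each output $o$: \emph{masks} $\theta^D_{o,1},\dots,\theta^D_{o,n}$ with keepers
$1,\dots,n$, uniform subject to the equation $\sum_k\theta^D_{o,k}=0$.
\end{enumerate}
\item[] \emph{Also in round 3.} For each term $(x,x')$, each party $k$ shows its rows of
$[x_k]-[\xi]$ and $[x'_k]-[\eta]$, where $\xi,\eta,\zeta$ is its own triple for that term.
\item[] \emph{After round 3.}
\begin{enumerate}
\item Replace all sharings of disqualified dealers by zero. Call $x_k$ \emph{exposed} if the owner
$D$ of $x$ is disqualified or $k\in C_D$. An exposed value is known to everyone.
\item Party $k$ is \emph{out} if it is disqualified, or $k\in C_k$, or a row that it showed for an
unexposed value is rejected.
\item If $k$ is not out, express each product $x_kx'_k$ as a public affine function of values kept
by $k$. If a factor is exposed, use the first such factor as a coefficient. Otherwise let
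$\delta,\epsilon$ be the constant terms of the two rows shown, and use
\begin{equation}\label{eq:beaver}
x_kx'_k=\zeta+\delta\eta+\epsilon\xi+\delta\epsilon .
\end{equation}
Let $P_{o,k}$ be the sum over $\Pi_o$ of these affine functions, applied to the sharings. If $k$ is
out, let $P_{o,k}=0$.
\end{enumerate}
\item[] \emph{Round 4.} Reconstruct $G_{o,k}=L_kP_{o,k}+\sum_D[\theta^D_{o,k}]$ for all $o$ and $k$.
For each $k$ that is out, also reconstruct every $[x_k]$. For each $o$, output
\begin{equation}\label{eq:out}
c_o+\sum_{k\in[n]}G_{o,k}(k,0)+\sum_{k\text{ out}}L_k\sum_{(x,x')\in\Pi_o}x_kx'_k .
\end{equation}
\end{itemize}}
\end{algorithm}

\subsection{Analysis}

From now on the sharings are the $F^*_\sigma$ of Lemma~\ref{lem:commit}, or zero for a disqualified
dealer. The values $x$ that they define are the \emph{committed inputs}.

\begin{lemma}\label{lem:correct}
W.h.p., the committed inputs are bits, those of honest parties are their actual inputs, no honest
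party is out, and \eqref{eq:out} equals $\Phi_o$ on the committed inputs.
\end{lemma}
\begin{proof}
Zero sharings satisfy all the equations in Algorithm~\ref{alg:mpc}. So by Lemma~\ref{lem:commit},
the equations hold for every dealer, and honest dealers keep their values. This gives the first two
claims.

Suppose that $k$ survives, $k\notin C_k$, and $x_k$ is unexposed. Then $[x_k]-[\xi]$ is admissible
for $k$, and the same holds for $[x'_k]-[\eta]$ if $x'_k$ is unexposed. By Lemmas~\ref{lem:commit}(a)
and~\ref{lem:show}, no honest party is out. Lemma~\ref{lem:show} also gives $\delta=x_k-\xi$ and
$\epsilon=x'_k-\eta$ whenever \eqref{eq:beaver} is used. That identity then follows from
$\zeta=\xi\eta$.

All slots in $P_{o,k}$ have keeper $k$. Hence $P_{o,k}(k,0)=\sum_{\Pi_o}x_kx'_k$ for every $k$ that
is not out. Reconstruction is correct by Lemma~\ref{lem:show}, and each dealer's masks sum to zero.
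So \eqref{eq:out} equals $c_o+\sum_{\Pi_o}\sum_kL_kx_kx'_k$. The products $x_kx'_k$ lie on a
polynomial of degree at most $2t$ with constant term $xx'$, so this is $\Phi_o$.
\end{proof}

Let $J$ be the following data about the honest dealers' sharings: all their corrupt rows, the entire
sharings $[x_k]$ with $k\in T$, and the honest parts of the rows that honest parties show in round
three. Note that $J$ does not depend on the adversary's messages.

\begin{lemma}\label{lem:J}
The distribution of $J$ does not depend on the honest inputs.
\end{lemma}
\begin{proof}
For each honest input bit $x$, the values $x_k$ with $k\in T$ are independent and uniform, since
$|T|\le t$. The masks are independent of the inputs. Every other slot has its keeper in $H\cup\{0\}$,
so by Lemma~\ref{lem:poly}(b) its corrupt rows are independent of its value. The first two parts of
$J$ therefore have a fixed distribution.

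By the same lemma, the corrupt rows of an honest party's $[\zeta]$ are independent of its $[\xi]$ and
$[\eta]$, which are independent uniform sharings. Condition on the first two parts of $J$ and on all
honest sharings $[x_k]$. By Lemma~\ref{lem:poly}(c), row $k$ of each $[\xi]$ and $[\eta]$ dealt by an
honest $k$ is uniform subject to its values on $T$, and these rows are independent. Each occurs in
exactly one of the rows that $k$ shows. So the honest parts of the shown rows are independent and
uniform subject to their values on $T$. Those values are determined by the corrupt rows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mpc}]
By Proposition~\ref{prop:abt} and sequential composition~\cite{Can00}, it suffices to show that
Algorithm~\ref{alg:mpc} securely computes $\Phi$.

The simulator samples $J$ with all honest inputs set to zero, and uses it to run the algorithm of
Lemma~\ref{lem:sim} for three rounds. By Lemmas~\ref{lem:sim} and~\ref{lem:J}, the view, the
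decisions, the packets from corrupt dealers and $J$ have exactly their real joint distribution. From
the final packets, the simulator computes the sharings of the corrupt dealers. It submits their
committed inputs and receives the outputs $\Phi_o$. In the rest of the proof we exclude the failure
events of Lemmas~\ref{lem:pub}, \ref{lem:commit} and~\ref{lem:show} for the first three rounds.

To continue for a fourth round, the algorithm of Lemma~\ref{lem:sim} needs the honest parts of the
combinations being reconstructed. No honest dealer $D$ has an honest party in $C_D$, so restricting
to the admissible part does not affect them. Only corrupt parties are out, so the sharings $[x_k]$
that are needed belong to $J$. It remains to sample the honest parts $G^{\mathrm{hon}}_{o,k}$ of the
$G_{o,k}$.

Fix an honest dealer $D_0$. For each $o$, its sharings $[\theta^{D_0}_{o,k}]$, $k\in[n]$, are uniform
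subject to $\sum_k[\theta^{D_0}_{o,k}](k,0)=0$, and are independent of all other honest sharings. By
Lemma~\ref{lem:sim}, the first three rounds depend on them only through their corrupt rows. In the
real protocol, condition on all the data generated so far and on all other honest sharings. Then,
independently for each $o$, the tuple $(G^{\mathrm{hon}}_{o,k})_{k\in[n]}$ is uniform among the
tuples of sharings with the given corrupt rows and the given value of
\[
\sum_{k\in[n]}G^{\mathrm{hon}}_{o,k}(k,0).
\]
The corrupt rows are determined by $J$ and the public coefficients. By Lemma~\ref{lem:correct}, the
displayed sum is obtained by equating \eqref{eq:out} with $\Phi_o$. Every other quantity
in~\eqref{eq:out} comes from public constants, the corrupt dealers' sharings, or $J$. So the simulator
knows this affine space of tuples, and samples from it uniformly.

Outside the excluded events, the simulated view thus has exactly the real distribution. By
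Lemma~\ref{lem:correct}, w.h.p.\ the real honest outputs are the values delivered by the trusted
party. Taking $q$ as in Section~\ref{sec:prelim} bounds the statistical distance by $2^{-\kappa}$.

Finally, the protocol has four rounds, and the numbers of slots, equations and rows shown are
polynomial in $n$ and the size of $\Phi$. The bound in the proof of Theorem~\ref{thm:vss}, with
Proposition~\ref{prop:abt}, gives the stated running time.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that statistical security against any dishonest minority is achievable in the optimal
number of rounds at a cost polynomial in the number of parties. Three rounds suffice for verifiable
sharing and for single-input functionalities, and four suffice for general computation.

Three questions remain. First, our polynomials have large degree, and we have not tried to optimize
them. How little communication can a three-round sharing protocol use? Second, our proofs are for a
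static adversary. Do the same bounds hold against adaptive corruptions? Third,
Theorem~\ref{thm:mpc} inherits an exponential dependence on circuit depth from the reduction to
degree two. Any improvement to that reduction carries over directly, since
Algorithm~\ref{alg:mpc} is polynomial in the size of $\Phi$. Can the dependence be removed?

\end{document}
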